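\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}

\begin{center}
{\large \bf Compact almost complex manifolds of positive bisectional curvature}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{0.4 cm}

\section{The main result}
We extend the Frankel conjecture to almost complex manifolds: positive bisectional curvature forces the homotopy type and the Chern classes of $\CP^n$, with no condition on the Nijenhuis tensor.\\

Let $(M,J)$ be a compact connected almost complex manifold of real dimension $2n$, and let $g=\langle\cdot,\cdot\rangle$ be an almost Hermitian metric. Its canonical connection $\nabla$ is the unique one which preserves $g$ and $J$ and whose torsion satisfies $T(JX,JX')=-T(X,X')$. The bisectional curvature is
$$B(X,v)=\langle R(X,JX)Jv,v\rangle ,$$
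where $R$ is the curvature of $\nabla$. It is called positive if $B(X,v)>0$ for all nonzero $X,v$. This is the usual notion for K\"ahler metrics, and it persists under small non-integrable deformations of $J$.

We shall need only a weaker property. Make $E=T^*M$ a complex vector bundle by $ip=p\circ J$, and write $p=\langle v,\cdot\rangle$. A tangent vector to $E$ is a pair $\zeta=(X,V)$, where $X$ is its projection to $M$ and $V$ is the covariant derivative of $v$. Then
$$I(X,V)=(JX,-JV)$$
is an almost complex structure on $E$, the usual one if $J$ is integrable. Set $d^cu=-du\circ I$ and $L_u(\zeta)=dd^cu(\zeta,I\zeta)$. We say that $(M,J)$ has {\em ample tangent bundle} if there is a function $\rho$ on $E$, smooth and positive off the zero section, such that there
\begin{equation}\label{ample}
\rho(cp)=|c|^2\rho(p)\ \ (c\in\C),\qquad L_\rho(\zeta)>0\ \ (\zeta\neq0).
\end{equation}
On complex manifolds this is ampleness in the usual sense (Kobayashi \cite{Ko}). For $\rho=|p|^2$ one has $d^c\rho(\zeta)=-2\langle Jv,V\rangle$. Differentiating once more gives
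\begin{equation}\label{levi}
\begin{gathered}
dd^c\rho(\zeta_1,\zeta_2)=-4\langle JV_1,V_2\rangle-2\langle R(X_1,X_2)v,Jv\rangle,\\
L_\rho(\zeta)=4|V|^2+2B(X,v).
\end{gathered}
\end{equation}
So positive bisectional curvature implies (\ref{ample}).\\

\noindent {\bf Main Theorem} {\em Let $(M,J)$ be a compact connected almost complex manifold of real dimension $2n$ which has a metric of positive bisectional curvature or, more generally, ample tangent bundle. Then there is a homotopy equivalence $M\to\CP^n$ such that the pull-back $h$ of the hyperplane class satisfies
$$c(M,J)=(1+h)^{n+1}.$$
Moreover $J$ is tamed by a symplectic form, and any two points of $M$ lie on a $J$-holomorphic sphere on which $h$ has degree one.}\\

\noindent {\bf Corollary} {\em If $J$ is integrable, then $M$ is biholomorphic to $\CP^n$. If $J$ is arbitrary and $n\leq3$, then $M$ is diffeomorphic to $\CP^n$.}\\

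The integrable case is the theorem of Siu-Yau \cite{SY} for K\"ahler metrics and of Mori \cite{Mo} for ample tangent bundles. The search for a proof by the K\"ahler-Ricci flow motivated the curvature estimate of Cao-Chen-Zhu \cite{CCZ}; see also Chen-Tian \cite{CT}, Chen-Sun-Tian \cite{CST} and He-Sun \cite{HS}. Proofs of Mori's theorem in characteristic zero are known as well (see Du-Guo-Xie \cite{DGX} and the references there). All these arguments need $J$ to be integrable. Without integrability, bisectional curvature has been studied by Tosatti \cite{To} and Yu \cite{Yu}, with applications to Schwarz lemmas and nonpositive curvature. We know of no earlier result which determines the topology when it is positive.

Our proof uses none of the classification results above. We show that ampleness joins the standard contact form of the cosphere bundle, through contact forms, to one whose Reeb flow rotates the fibers. The contact Bott-Samelson theorem of Frauenfelder-Labrousse-Schlenk \cite{FLS} then gives the homotopy type. Next we make $M$ a monotone Lagrangian submanifold of the projective completion of $T^*M$. A parity constraint from the work of Biran-Cornea \cite{BC} produces the spheres, and these determine the Chern classes. The model for this construction is the antidiagonal in $\CP^n\times\CP^n$. For such compactifications of cotangent bundles, and their use in Floer theory, see Audin \cite{Au}, Biran \cite{Bi} and Bimmermann \cite{Bim}. A related completion of the cotangent bundle of a K\"ahler manifold was studied by Greb-Wong \cite{GW}.

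The same path of contact forms gives a sharp comparison theorem, which appears to be new even for K\"ahler metrics. Let $g_{FS}$ be the Fubini-Study metric of holomorphic sectional curvature $4$.\\

\noindent {\bf Comparison Theorem} {\em Let $g$ be a Hermitian metric on $\CP^n$ of positive bisectional curvature with $B(X,v)\geq4\langle X,v\rangle^2$. (This holds if $B$ is at least the Fubini-Study expression $2(|X|^2|v|^2+\langle X,v\rangle^2+\langle JX,v\rangle^2)$.) Then a compactly supported Hamiltonian diffeomorphism of $T^*\CP^n$ maps $\{|p|_g\leq1\}$ into $\{|p|_{g_{FS}}\leq1\}$.}\\

Thus among such metrics $g_{FS}$ maximizes every symplectic capacity of the unit codisc bundle.

\medskip
\noindent {\bf Remark} For non-integrable $J$ and $n\geq4$ we do not determine the diffeomorphism type of $M$, only its homotopy type and characteristic classes.

\section{The proof}

Recall that a $2$-form $\omega$ {\em tames} $I$ if $\omega(\zeta,I\zeta)>0$ for $\zeta\neq0$; such a form is nondegenerate. Identify $M$ with the zero section of $E$, and let $\theta(\zeta)=\langle v,X\rangle$ be the Liouville form. Then
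$$d\theta(\zeta_1,\zeta_2)=\langle V_1,X_2\rangle-\langle V_2,X_1\rangle+\langle v,T(X_1,X_2)\rangle .$$
Since $T(X,JX)=0$, we obtain the identity on which the proof rests:
\begin{equation}\label{anti}
d\theta(\zeta,I\zeta)=0 .
\end{equation}

Fix $\rho$ as in (\ref{ample}). Put $\eta=\frac12d^c\rho$ on $E\setminus M$, and let $e$ be the Euler vector field. Multiplication by complex scalars preserves $I$, so homogeneity and Cartan's formula give
\begin{equation}\label{euler}
\begin{gathered}
\eta(e)=0,\qquad \eta(Ie)=\rho,\\
\iota_ed\theta=\theta,\qquad \iota_ed\eta=2\eta,\qquad \iota_{Ie}d\eta=-d\rho .
\end{gathered}
\end{equation}
We also have the chain rule
\begin{equation}\label{chain}
L_{F(u)}(\zeta)=F'(u)L_u(\zeta)+F''(u)\big(du(\zeta)^2+d^cu(\zeta)^2\big).
\end{equation}
The form $dd^c\log\rho$ is $\C^*$-invariant and annihilates $e$ and $Ie$. On the complementary $I$-invariant subspace $\ker d\rho\cap\ker d^c\rho$ we have $L_{\log\rho}=L_\rho/\rho$. Hence $L_{\log\rho}\geq0$, and $dd^c\log\rho$ descends to a taming form on the bundle of lines $Z=\mathbb{P}(E)$. By (\ref{chain}), at points of $\Sigma=\{\rho=1\}$,
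\begin{equation}\label{square}
d\eta(\zeta,I\zeta)\geq2\,\eta(\zeta)^2 .
\end{equation}

\medskip
\noindent {\bf Lemma 1} {\em For every $t\in[0,\pi/2]$, the form $\lambda_t=\cos t\;\theta+\frac12\sin t\;\eta$ is a contact form on $\Sigma$. The Reeb flow of $\lambda_{\pi/2}$ is periodic.}

\medskip
\noindent {\em Proof.} The form $\theta$ is contact because $\Sigma$ is fiberwise starshaped. The form $d\eta$ is symplectic on $E\setminus M$ by (\ref{ample}). So by (\ref{euler}), $\eta$ is contact on $\Sigma$ with Reeb field $Ie$, which rotates the fibers.

For $0<t<\pi/2$ put $a=\frac12\tan t$ and $\omega_a=d\theta+a\,d\eta$. By (\ref{anti}), $\omega_a$ tames $I$. Define $\zeta_a$ along $\Sigma$ by $\iota_{\zeta_a}\omega_a=-\frac12d\rho$. It spans the kernel of $\omega_a$ on $T\Sigma$. Write $x=\theta(\zeta_a)$ and $y=\eta(\zeta_a)$. Computing $\omega_a(e,\zeta_a)$ and $\omega_a(\zeta_a,I\zeta_a)$ in two ways, we find
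\begin{equation}\label{xy}
x+2ay=1,\qquad y=a\,d\eta(\zeta_a,I\zeta_a)>0 .
\end{equation}
By (\ref{square}), $y\geq2ay^2$, and therefore $x\geq0$. Thus $\lambda_t(\zeta_a)=(x+ay)\cos t>0$, and $\lambda_t$ is contact. \hfill$\Box$

\medskip
By Gray's theorem (\cite{Ge}, Theorem 2.2.2), there is an isotopy $\phi_t$ of $\Sigma$, starting at the identity, with
\begin{equation}\label{gray}
\phi_t^*\lambda_t=f_t\theta,\qquad f_0=1,\qquad \partial_t\log f_t=\dot\lambda_t(\mathcal{R}_t)\circ\phi_t ,
\end{equation}
where $\mathcal{R}_t$ is the Reeb field of $\lambda_t$. In particular $f_{\pi/2}\theta$ defines the standard contact structure and has periodic Reeb flow.

We next compactify $E$. Let $\pi:Y=\mathbb{P}(E\oplus\C)\to M$ be the bundle of lines, so that $Y=E\cup Z$. Let $\xi=c_1(\mathcal{O}(1))$, the class dual to $Z$. The connection $\nabla$ induces a horizontal distribution on $Y$, and so $I$ extends smoothly to $Y$.\\

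\noindent {\bf Lemma 2} {\em There are a symplectic form $\Omega$ on $Y$ and an almost complex structure $J_Y$ tamed by $\Omega$ such that:

(a) $J_Y=I$ on the fibers, and $\pi$ is $(J_Y,J)$-holomorphic;

(b) the zero section $M$ is Lagrangian;

(c) $[\Omega]$ is a positive multiple of $\xi$, and $c_1(Y,J_Y)=(n+1)\xi$.

\noindent Moreover $J$ is tamed by a symplectic form $\varpi$ on $M$.}

\medskip
\noindent {\em Proof.} Choose $\delta>0$ with $\delta|p|^2\leq\rho/2$, and let $\psi$ be a regularized maximum of $\rho$ and $1+\delta|p|^2$. Then $\psi$ is smooth on $E$ and strictly plurisubharmonic on each fiber. It equals $1+\delta|p|^2$ near $M$, and we may assume that it equals $\rho$ where $\rho\geq3$. Let $\chi$ be a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For large constants $C$ and $K$ put
$$\Omega=K\,dd^c\log(K+\psi)+C\,d\big(\chi(\rho/K)\,\theta\big).$$
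The form $dd^c\log(1+|p|^2)$ extends to $Y$ as a multiple of the curvature of $\mathcal{O}(1)$, representing $4\pi\xi$. The function $\log(K+\psi)-\log(1+|p|^2)$ extends smoothly to $Y$. Hence $\Omega$ is a smooth closed form on $Y$ in the class $4\pi K\xi$. Near $M$ it is the differential of $K\,d^c\psi/(K+\psi)+C\theta$, which vanishes at points of $M$. So $\Omega$ restricts to zero on $M$.

We claim that $C$ and $K$ can be chosen so that
\begin{quote}
$(*)$ \ $\Omega(\zeta,I\zeta)>0$ whenever $\zeta\neq0$ is tangent to a fiber or $\Omega$-orthogonal to a fiber.
\end{quote}

On the compact set $\{\rho\leq3\}$, the form $\Omega$ converges to $\Omega_\infty=dd^c\psi+C\,d\theta$ as $K\to\infty$, and $\Omega_\infty(\zeta,I\zeta)=L_\psi(\zeta)$ by (\ref{anti}). This is positive for vertical $\zeta$. If $\zeta=(X,V)$ is $\Omega_\infty$-orthogonal to the fiber, then pairing it with the vertical vector $(0,X)$ gives
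$$C|X|^2=dd^c\psi\big(\zeta,(0,X)\big)\leq C_0|\zeta||X|,$$
with $C_0$ independent of $C$. For large $C$ such a vector is therefore so nearly vertical that $L_\psi(\zeta)>0$. Fix such a $C$. Since $(*)$ is an open condition, it holds for $\Omega$ on $\{\rho\leq3\}$ when $K$ is large.

On $\{\rho\geq3\}\cup Z$, the dilation $p\mapsto\sqrt K\,p$ pulls $\Omega/K$ back to
\begin{equation}\label{outer}
dd^c\log(1+\rho)+CK^{-1/2}\,d\big(\chi(\rho)\theta\big).
\end{equation}
The first term tames $I$ on $Y\setminus M$. Off $Z$ this follows from (\ref{chain}) with $u=\log\rho$. Along $Z$, write it as $dd^c\log\rho+dd^c\log(1+1/\rho)$. The first summand is the pull-back of a taming form under the holomorphic projection $Y\setminus M\to Z$. The function $\log(1+1/\rho)$ has a transversally nondegenerate minimum along $Z$, so its Levi form there is nonnegative, and positive on vectors not tangent to $Z$. The sum is thus positive. Now the second term of (\ref{outer}) contributes nothing to the value on $(\zeta,I\zeta)$ where $\rho\leq1$, by (\ref{anti}). On the compact set $\{\rho\geq1\}\cup Z$ it is small when $K$ is large. So (\ref{outer}) tames $I$ on $Y\setminus M$, and $(*)$ is proved.

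Let $\mathcal{H}$ be the $\Omega$-orthogonal complement of the fibers. Define $J_Y$ to be $I$ on the fibers and the lift of $J$ on $\mathcal{H}$. For nonzero $\zeta\in\mathcal{H}$ the difference $J_Y\zeta-I\zeta$ is vertical, so $\Omega(\zeta,J_Y\zeta)=\Omega(\zeta,I\zeta)>0$. Hence $\Omega$ tames $J_Y$. This proves (a) and (b). The vertical tangent bundle has first Chern class $(n+1)\xi+\pi^*c_1(E)$, and $c_1(E)=-c_1(M)$, which gives (c).

Finally let $\varpi$ be the fiber integral of $\Omega^{n+1}$. It is closed. If $\zeta\in\mathcal{H}$ denotes the lift of $X\neq0$, then $\varpi(X,JX)$ is the integral of $(n+1)\,\Omega(\zeta,J_Y\zeta)\,\Omega^n$ over the fiber, which is positive. \hfill$\Box$

\medskip
To find the homotopy type we use\\

\noindent {\bf The contact Bott-Samelson theorem (\cite{FLS})} {\em Let $M$ be a closed manifold of dimension at least two. Suppose that some contact form for the standard contact structure on its cosphere bundle has all Reeb orbits closed. Then $\pi_1(M)$ is finite, and the universal cover has the integral cohomology ring of a compact rank one symmetric space.}\\

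By (\ref{gray}) this applies to our $M$. The universal cover $\widetilde M$ is compact and symplectic, so its cohomology ring is $\Z[h]/(h^{n+1})$ with $h$ of degree two. A deck transformation preserves the pull-back of $[\varpi]$, so it acts trivially on real cohomology. Its Lefschetz number is then $n+1$, so it has a fixed point and is the identity. Thus $M$ is simply connected. The map $M\to\CP^n$ classifying either generator $\pm h$ induces an isomorphism on integral cohomology, and is therefore a homotopy equivalence.

We turn to the spheres and the Chern classes. We write $h$ also for $\pi^*h$, and use genus zero Gromov-Witten invariants of the monotone manifold $Y$ as in \cite{MS}. The classes $A\in H_2(Y;\Z)$ of least positive area are those with $\xi\cdot A=1$. Denote by $A_k$ the one with $h\cdot A_k=k$. Spheres in these classes are simple and cannot bubble. Let $\mu\in H^{2n}(Y;\Z)$ be dual to $M$, oriented by $J$. Define integers
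$$N_k=\langle\mu,\mathrm{pt}\rangle_{A_k},$$
which count the spheres in $A_k$ passing through a point and meeting $M$. Only finitely many are nonzero, by Gromov compactness. We need the following facts.\\

\noindent {\bf The quantum module structure (Biran-Cornea \cite{BC}, Section 2)} {\em Let $L$ be a closed connected monotone Lagrangian in a closed symplectic manifold $Y$, with minimal Maslov number $N_L\geq2$. Let $\Lambda=\Z_2[t,t^{-1}]$ with $\deg t=-N_L$. The quantum homology $QH(L)$ is the homology of a deformation of the Morse complex of $L$ over $\Lambda$. It is a module over $QH(Y)=H_*(Y;\Z_2)\otimes\Lambda$, and there is a degree preserving module map $i_L:QH(L)\to QH(Y)$. The action and the map $i_L$ deform the classical intersection action and the map induced by inclusion.}\\

\noindent {\bf Lemma 3} {\em $N_k$ is odd for some $k\neq0$.}

\medskip
\noindent {\em Proof.} Since $M$ is simply connected, $\pi_2(Y)\to\pi_2(Y,M)$ is onto. By Lemma 2, $M$ is then monotone with minimal Maslov number $2n+2>\dim M+1$. For degree reasons the Morse differential is undeformed, and
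$$QH_{2n-2}(M)=H_{2n-2}(M;\Z_2),\qquad QH_{2n}(Y)=H_{2n}(Y;\Z_2).$$
So neither the action of $[Z]$ on $[M]$ nor $i_M[M]$ has a quantum correction. The first is zero because $Z\cap M=\emptyset$. Applying $i_M$, we get $[Z]*[M]=0$ in $QH(Y)$. The coefficient of $[Y]\,t$ in this product is $\sum_k\langle\xi,\mu,\mathrm{pt}\rangle_{A_k}$ modulo $2$. By the divisor axiom, $\sum_kN_k$ is even.

It remains to show that $N_0=\pm1$. A $J_Y$-holomorphic sphere $u$ in $A_0$ projects to a null-homologous $J$-holomorphic sphere, which is constant because $\varpi$ tames $J$. So $u$ is a line in a fiber. The linearized Cauchy-Riemann operator preserves the vertical subbundle $\mathcal{O}(2)\oplus\mathcal{O}(1)^{n-1}$ of $u^*TY$. It is the standard $\bar\partial$ there and on the trivial quotient bundle, so it is onto. Through a point of $Y\setminus M$ there is exactly one such line which meets $M$. This solution is transverse, because $M$ is transverse to the fiber. Hence $N_0=\pm1$. \hfill$\Box$

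\medskip
Fix $k$ as in Lemma 3, and put $D=h-k\xi$, so that $D\cdot A_k=0$. Define $\Gamma:H^j(Y;\mathbb{Q})\to H^{j-2n}(Y;\mathbb{Q})$ by
$$\int_Y\Gamma(\sigma)\,\tau=\langle\sigma,\tau\rangle_{A_k}.$$
Then $\Gamma(\mu)=N_k\cdot1$. In quantum cohomology with coefficients in the group ring of $H_2(Y)$ we have $D*(\xi*\sigma)=\xi*(D*\sigma)$. Compare the coefficients of $A_k$. As $A_k$ is not a sum of two classes of positive area, the divisor axiom gives
\begin{equation}\label{commute}
D\,\Gamma(\sigma)=\Gamma(D\sigma).
\end{equation}
The class $D^{n+1}\mu$ has degree $4n+2>\dim Y$, so it vanishes. Therefore $N_kD^{n+1}=\Gamma(D^{n+1}\mu)=0$, that is,
\begin{equation}\label{nil}
(\xi-h/k)^{n+1}=0 .
\end{equation}
On the other hand, $H^*(Y)$ is free over $H^*(M)$ with basis $1,\xi,\dots,\xi^n$, and
\begin{equation}\label{LH}
\sum_{j=0}^n(-1)^jc_j(M)\,\xi^{n+1-j}=0 .
\end{equation}
Expanding (\ref{nil}), using $h^{n+1}=0$ and subtracting (\ref{LH}), we obtain
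$$c_j(M)=\binom{n+1}{j}(h/k)^j,\qquad 1\leq j\leq n .$$
The Euler characteristic of $M$ is $n+1$ and $\int_Mh^n=\pm1$, so the case $j=n$ forces $k=\pm1$. Replacing $h$ by $kh$, we have $k=1$, $\int_Mh^n=1$ and $c(M)=(1+h)^{n+1}$.

Since $\xi\mu=0$, we have $D^n\mu=h^n\mu=\mathrm{pt}$. So (\ref{commute}) gives $\Gamma(\mathrm{pt})=N_1D^n$, and
$$\langle\mathrm{pt},h^n\rangle_{A_1}=N_1\int_YD^nh^n=\pm N_1\neq0 .$$
Here $h^n$ is dual to a fiber of $\pi$. By Gromov compactness there is a $J_Y$-holomorphic sphere in $A_1$ through any given point which meets any given fiber. Its projection is a $J$-holomorphic sphere of degree one through two prescribed points of $M$. This proves the Main Theorem.

\medskip
For the Corollary, suppose first that $J$ is integrable. Then $K_M^{-1}$, the determinant of an ample bundle, is ample. Thus $M$ is a Fano manifold of index $n+1$, which is $\CP^n$ by Kobayashi-Ochiai \cite{KO}. Now let $J$ be arbitrary. The case $n=1$ is clear. For $n=2$, the adjunction formula shows that a sphere of degree one is embedded, with self-intersection $1$. As $b_2(M)=1$, McDuff's theorem \cite{Mc} shows that $(M,\varpi)$ is symplectomorphic to $\CP^2$ up to scale. For $n=3$, $M$ is simply connected and spin, with the cohomology ring of $\CP^3$ and $p_1=c_1^2-2c_2=4h^2$. By Wall's classification \cite{Wa} it is diffeomorphic to $\CP^3$.

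\medskip
Finally we prove the Comparison Theorem. Take $\rho=|p|_g^2$ in Lemma 1, and write $\zeta_a=(X,V)$. Then $x=\langle v,X\rangle$ and $y=-\langle Jv,V\rangle$. By (\ref{levi}) and (\ref{xy}),
$$y=a\big(2|V|^2+B(X,v)\big)\geq a\,(2y^2+4x^2).$$
As $1-2ay=x$, this says $xy\geq4ax^2$. Since $x\geq0$ and $y>0$, we conclude that $y\geq4ax$. Hence
$$\dot\lambda_t(\zeta_a)=\tfrac12\cos t\;(y-4ax)\geq0,$$
and (\ref{gray}) gives $f_{\pi/2}\geq1$. For $g_{FS}$ one has $\langle R(v,X')v,Jv\rangle=-4\langle Jv,X'\rangle$ when $|v|=1$. Substituting in (\ref{levi}) shows that $\zeta_a=(xv,-yJv)$ with $y=4ax$. So $f_{\pi/2}\equiv1$ in that case.

The functions $\rho_s=(1-s)|p|_g^2+s|p|_{g_{FS}}^2$, $0\leq s\leq1$, all satisfy (\ref{ample}). Identify each $\{\rho_s=1\}$ with the space $S$ of rays in $E$. The forms $\theta$ and $\eta$ become $\theta_s=\rho_s^{-1/2}\theta$ and $\eta_s=\frac12d^c\log\rho_s$. By (\ref{gray}) there are diffeomorphisms $\phi^s$ of $S$, smooth in $s$, with
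$$(\phi^s)^*(\tfrac12\eta_s)=f^s\theta_s,\qquad f^0\geq1,\qquad f^1\equiv1 .$$
All the $\eta_s$ have the same Reeb field $Ie$, on which $\partial_s\eta_s$ vanishes. So Gray's theorem also gives an isotopy $\kappa_s$ with $\kappa_s^*\eta_s=\eta_0$. Then $\Phi_s=(\phi^s)^{-1}\circ\kappa_s\circ\phi^0$ is an isotopy of contactomorphisms of the standard structure, with $\Phi_0=\mathrm{id}$ and $\Phi_1^*\theta_1=f^0\theta_0$. It lifts to a homogeneous Hamiltonian isotopy $\widehat\Phi_s$ of $E\setminus M$ preserving $\theta$, and
$$|\widehat\Phi_1(p)|_{g_{FS}}=|p|_g/f^0\leq|p|_g .$$
Cut off the Hamiltonian outside a neighborhood of the compact set swept out by $\{|p|_g=1\}$. The resulting diffeomorphism of $E$ maps $\{|p|_g\leq1\}$ onto the starshaped domain bounded by $\widehat\Phi_1(\{|p|_g=1\})$, which lies in $\{|p|_{g_{FS}}\leq1\}$. \hfill$\Box$

\begin{thebibliography}{99}

\bibitem{Au} M. Audin, {\em Lagrangian skeletons, periodic geodesic flows and symplectic cuttings}, Manuscripta Math. {\bf 124} (2007), 533-550.

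\bibitem{Bim} J. Bimmermann, {\em Hofer-Zehnder capacity of disc tangent bundles of projective spaces}, arXiv:2306.11382.

\bibitem{Bi} P. Biran, {\em Lagrangian non-intersections}, Geom. Funct. Anal. {\bf 16} (2006), 279-326.

\bibitem{BC} P. Biran and O. Cornea, {\em Rigidity and uniruling for Lagrangian submanifolds}, Geom. Topol. {\bf 13} (2009), 2881-2989.

\bibitem{CCZ} H.-D. Cao, B.-L. Chen and X.-P. Zhu, {\em Ricci flow on compact K\"ahler manifolds of positive bisectional curvature}, C. R. Math. Acad. Sci. Paris {\bf 337} (2003), 781-784.

\bibitem{CST} X. Chen, S. Sun and G. Tian, {\em A note on K\"ahler-Ricci soliton}, Int. Math. Res. Not. (2009), 3328-3336.

\bibitem{CT} X. Chen and G. Tian, {\em Ricci flow on K\"ahler-Einstein manifolds}, Duke Math. J. {\bf 131} (2006), 17-73.

\bibitem{DGX} Y.-H. Du, B. Guo and S.-Y. Xie, {\em Analytic construction of rational curves on Fano manifolds}, arXiv:2609.11612.

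\bibitem{FLS} U. Frauenfelder, C. Labrousse and F. Schlenk, {\em Slow volume growth for Reeb flows on spherizations and contact Bott-Samelson theorems}, J. Topol. Anal. {\bf 7} (2015), 407-451.

\bibitem{Ge} H. Geiges, {\em An Introduction to Contact Topology}, Cambridge Univ. Press, 2008.

\bibitem{GW} D. Greb and M. L. Wong, {\em Canonical complex extensions of K\"ahler manifolds}, J. London Math. Soc. {\bf 101} (2020), 786-827.

\bibitem{HS} W. He and S. Sun, {\em Frankel conjecture and Sasaki geometry}, Adv. Math. {\bf 291} (2016), 912-960.

\bibitem{Ko} S. Kobayashi, {\em Negative vector bundles and complex Finsler structures}, Nagoya Math. J. {\bf 57} (1975), 153-166.

\bibitem{KO} S. Kobayashi and T. Ochiai, {\em Characterizations of complex projective spaces and hyperquadrics}, J. Math. Kyoto Univ. {\bf 13} (1973), 31-47.

\bibitem{Mc} D. McDuff, {\em The structure of rational and ruled symplectic $4$-manifolds}, J. Amer. Math. Soc. {\bf 3} (1990), 679-712.

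\bibitem{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic Curves and Symplectic Topology}, second edition, Amer. Math. Soc., 2012.

\bibitem{Mo} S. Mori, {\em Projective manifolds with ample tangent bundles}, Ann. of Math. {\bf 110} (1979), 593-606.

\bibitem{SY} Y.-T. Siu and S.-T. Yau, {\em Compact K\"ahler manifolds of positive bisectional curvature}, Invent. Math. {\bf 59} (1980), 189-204.

\bibitem{To} V. Tosatti, {\em A general Schwarz lemma for almost-Hermitian manifolds}, Comm. Anal. Geom. {\bf 15} (2007), 1063-1086.

\bibitem{Wa} C. T. C. Wall, {\em Classification problems in differential topology V. On certain $6$-manifolds}, Invent. Math. {\bf 1} (1966), 355-374.

\bibitem{Yu} C. Yu, {\em Curvature of almost Hermitian manifolds and applications}, arXiv:1209.5078.

\end{thebibliography}
\end{document}
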